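\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\renewcommand\geq{\geqslant}
\renewcommand\leq{\leqslant}
\newcommand\PP{\mathbb{P}^2}
\newcommand\CC{\mathbb{C}}
\newcommand\cO{\mathcal{O}}
\newcommand\cS{\mathcal{S}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\mdr}{mdr}

\begin{document}
\title{Almost maximizing curves with prescribed singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
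\maketitle

\begin{abstract}
A plane curve of degree $d$ with only simple singularities has total Milnor number at most $\frac34d^2$, the value approached by Persson's maximizing curves. We show that this is asymptotically the only restriction on a collection of $o(d^2)$ simple singularities: every such collection with total Milnor number at most $(\frac34-\varepsilon)d^2$ occurs on a curve of degree $d$ whose other singular points are nodes. We prove a similar statement on every polarized surface. We also find the asymptotic value of the least degree of an irreducible plane curve with prescribed large $A_k$ singularities and no others.

\medskip
\noindent\textbf{Mathematics Subject Classification (2020)} 14H50, 14H20, 14J17
\end{abstract}

\section{Introduction}

Deciding which collections of singularities occur on a complex plane curve of a given degree $d$ is an old problem, solved by Severi for nodes and still open for cusps, see the survey \cite{GS}. For curves with only ${\rm ADE}$ singularities, the basic obstruction comes from the double cover branched along the curve. Its exceptional curves are independent in $H^{1,1}$, and this bounds the total Milnor number $\mu$ by $\frac34d^2$. The curves for which the precise form of this bound is an equality are the \emph{maximizing curves} of Persson \cite{Persson}. Dimca and Pokora \cite{DP} characterized them as free curves, treated odd degrees, and studied the maximal number of $A_k$ points on a curve.

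The general sufficient conditions in the literature are far from this bound. After the work of Greuel, Lossen and Shustin \cite{GLS}, Shustin \cite{Shustin} proved that $\mu\leq\frac19(d^2-2d+3)$ suffices for arbitrary singularities. Shustin and Westenberger \cite{SW} showed that $\mu\leq\frac12d^2-O(d)$ suffices for simple singularities taken from a fixed finite list. Keilen and Tyomkin \cite{KT} gave conditions with smaller constants on arbitrary surfaces. The constant $\frac12$ is a natural barrier, because beyond it the singularities impose more conditions than the curve has coefficients. Curves beyond the barrier are known for special collections. Those of Persson and of Hirano \cite{Hirano} have many singular points of the same type. For a single point $A_k$, Gusein-Zade and Nekhoroshev \cite{GZN} reached $k\sim\frac{15}{28}d^2$, and Orevkov \cite{Orevkov} reached $k\sim\frac7{12}d^2$. In the introduction to \cite{GS}, Greuel and Shustin expect asymptotically optimal results only where the families of curves are smooth of the expected dimension, and report no systematic behaviour elsewhere.

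In this paper we show that the bound given by maximizing curves is asymptotically sufficient as soon as the singularities are large on average. The main result, Theorem \ref{main}, says that any $r$ simple singularities with total Milnor number $\mu$ occur on a plane curve of every degree
$$d\geq\sqrt{4\mu/3}+c\,\mu^{3/8}r^{1/8},$$
where $c$ is an absolute constant and all other singular points are nodes. The first term is optimal, and the second is negligible when $\mu/r\to\infty$. If no singularity of type $D$ is prescribed, then some irreducible curve of degree at most this bound has exactly the given singularities. Theorem \ref{surf} gives the optimal constant on every polarized surface. These results say nothing new about collections with bounded average Milnor number, such as collections of cusps.

The two theorems are stated in Section 2, which also contains three auxiliary lemmas. The construction is given in Section 3. It starts from Persson's curve $Q(x^m,y^m,z^m)=0$, where $Q=0$ is a conic inscribed in the coordinate triangle. Since $Q$ is symmetric, we may replace the three coordinates by the roots of a cubic equation over the surface, and this lets us concentrate the Milnor number at chosen points. As in \cite{GZN,Orevkov}, large singularities arise from high contact between auxiliary curves. We prescribe these contacts by Jacobi inversion and then correct each Milnor number by interpolation. Section 4 completes the proofs. In Section 5 we give examples and consequences, and use the tools of \cite{DP} to show that a restriction on the number of singular points is needed.

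\section{The bound for maximizing curves as a sufficient condition}

We work over $\CC$. As in \cite{Persson,DP}, a reduced curve is \textbf{simply singular} if each of its singular points has one of the following local equations:
\begin{equation}\label{ADE}
\begin{gathered}
A_k:\ \sigma^2+\xi^{k+1}\quad(k\geq1),\qquad D_k:\ \sigma^2\xi+\xi^{k-1}\quad(k\geq4),\\
E_6:\ \sigma^3+\xi^4,\qquad E_7:\ \sigma^3+\sigma\xi^3,\qquad E_8:\ \sigma^3+\xi^5.
\end{gathered}
\end{equation}
The subscript is both the Milnor and the Tjurina number, and its sum over the singular points of $C$ is denoted by $\tau(C)$. Each equation is quasi-homogeneous of weighted degree $1$, and adding terms of weighted degree greater than $1$ does not change its type, see \cite[\S12]{AGV}.

\begin{definition}
A \textbf{collection} $\cS$ is a list of $r\geq1$ types from \eqref{ADE}, with repetitions allowed. We write $\mu$ for the sum of their Milnor numbers and put
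$$R=\mu^{3/8}r^{1/8}=(r/\mu)^{1/8}\sqrt{\mu}.$$
Thus $\sqrt r\leq R\leq\sqrt\mu$.
\end{definition}

We first recall the necessary condition.

\begin{proposition}\label{upper}
A simply singular plane curve of degree $d$ satisfies $\tau(C)\leq\frac34d^2$. If $L$ is an ample divisor on a smooth projective surface $X$, then a simply singular curve $C\in|dL|$ satisfies $\tau(C)\leq\frac34d^2L^2+O(d)$.
\end{proposition}

\begin{proof}
In the plane, the case $d\leq3$ is clear. Otherwise $\tau(C)\leq3m(m-1)+1$ for $d=2m$, and $\tau(C)\leq3m^2+1$ for $d=2m+1$, by \cite[Propositions 2.3 and 5.1]{DP}.

On $X$, we may add a general curve of bounded degree and assume that $d=2m$. Let $Y$ be the minimal resolution of the double cover branched along $C$. Then
$$\chi(\cO_Y)=2\chi(\cO_X)+\tfrac12mL\cdot(mL+K_X),\qquad K_Y^2=2(K_X+mL)^2,\qquad q(Y)=q(X).$$
Hence $\tau(C)<h^{1,1}(Y)=10\chi(\cO_Y)-K_Y^2+2q(Y)=3m^2L^2+O(m)$.
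\end{proof}

Our main results are asymptotic converses of Proposition \ref{upper}.

\begin{theorem}\label{main}
There is an absolute constant $c$ such that the following holds for every collection $\cS$, with $d_0=\sqrt{4\mu/3}+cR$.
\begin{enumerate}
\item[a)] For every integer $d\geq d_0$ there is a reduced plane curve of degree $d$ whose singularities are the members of $\cS$ and possibly some further nodes.
\item[b)] Assume that $\cS$ has no member of type $D$ or, more generally, that these members have total Milnor number at most $R^2$. Then there is an irreducible plane curve of degree at most $d_0$ whose singularities are exactly the members of $\cS$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{surf}
Let $L$ be an ample divisor on a smooth projective surface $X$. There is a constant $c=c(X,L)$ such that, for every collection $\cS$ and every integer
$$d\geq\sqrt{\frac{4\mu}{3L^2}}+cR,$$
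the system $|dL|$ contains a reduced curve whose singularities are the members of $\cS$, at most $c$ further points of type $A$, and possibly some further nodes.
\end{theorem}

We prove the two theorems together. From now on, $X$ is a smooth projective surface and $H$ is a very ample divisor such that
\begin{equation}\label{H}
H^1(X,tH)=0\ \text{ for all }t\geq1,\qquad K_X\cdot H\leq e:=H^2.
\end{equation}
A line in $\PP^2$ has these properties, and so does any large multiple of an ample divisor. A smooth curve in $|bH|$ is irreducible, and its genus $g_b$ satisfies
$$2g_b-2\leq b(b+1)e,\qquad g_b\leq2eb^2.$$

Three lemmas will be needed. The first is a simple case of the Horace method of Hirschowitz \cite{Hirschowitz}, which was applied to the existence problem in \cite{GLS}.

\begin{lemma}\label{interp}
Let $\Gamma_i\in|b_iH|$, $1\leq i\leq j$, be smooth curves, not necessarily distinct, and let $b=\min b_i$. Let $Z$ be a finite subscheme of the divisor $\Gamma_1+\dots+\Gamma_j$, and let
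$$t\geq b_1+\dots+b_j+4+(\deg Z)/b.$$
Then the restriction $H^0(X,tH)\to H^0(Z,tH)$ is surjective. Its kernel has no base point on $X\setminus Z$ and separates the points of $X\setminus Z$.
\end{lemma}

\begin{proof}
Let $\sigma_i$ be an equation of $\Gamma_i$. We first prove surjectivity with $2$ in place of $4$. The ideals $\sigma_1\cdots\sigma_i\cO_Z$ filter $\cO_Z$, and the last one is zero. The $i$-th quotient is generated by $\sigma_1\cdots\sigma_{i-1}$, and is isomorphic to $\cO_{Z_i}$ for a subscheme $Z_i\subset\Gamma_i$ with $\deg Z_i\leq\deg Z$. Put $t'=t-b_1-\dots-b_{i-1}$. Then $t'>b_i$ and $t'b_ie-\deg Z_i>2g_{b_i}-2$. Hence both maps
$$H^0(X,t'H)\to H^0(\Gamma_i,t'H)\to H^0(Z_i,t'H)$$
are surjective, which proves the claim.

Now put $3$ in place of $4$, and let $x\notin Z$. Some section vanishes on $Z$ but not at $x$. Indeed, if $x$ lies on one of the $\Gamma_i$, we apply the claim to $Z\cup\{x\}$, and otherwise we take a multiple of $\sigma_1\cdots\sigma_j$. The products of such sections with sections of $H$ separate points.
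\end{proof}

\begin{lemma}\label{jet}
Let $y$ be a point of a smooth curve $\Gamma'\subset X$, and let $S$ be a simple type with Milnor number $\mu_0$. There are a germ $g$ at $y$ and a subscheme $Z\subset4\Gamma'$ supported at $y$, with $\deg Z\leq12\mu_0$, such that every germ which agrees with $g$ on $Z$ has type $S$.
\end{lemma}

\begin{proof}
Choose local coordinates with $\Gamma':\sigma=0$, and let $g$ be the equation from \eqref{ADE}. The weight of $\sigma$ is at least $1/3$, and that of $\xi$ is at least $1/(\mu_0+1)$. So we may define $Z$ by the ideal $(\sigma^4,\xi^{\mu_0+2})$.
\end{proof}

\begin{lemma}\label{abel}
Let $\Gamma$ be a smooth projective curve of genus $g$, and let $N_1,\dots,N_\nu$ be positive integers with $\nu\geq\max(1,3g)$. Every divisor class of degree $\sum N_i$ on $\Gamma$ contains a divisor $\sum N_ix_i$ with pairwise distinct points $x_i$.
\end{lemma}

\begin{proof}
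We may assume that $g>0$. Fix distinct points $x_i$ for $i>3g$, and divide the first $3g$ indices into three blocks of size $g$. The $j$-th block defines a morphism $\psi_j:\Gamma^g\to J_j$, $(x_i)\mapsto[\sum N_ix_i]$, to a component $J_j$ of $\Pic(\Gamma)$. Its differential is that of the Abel--Jacobi map with the columns multiplied by the $N_i$, so it is generically invertible. Hence $\psi_j$ is surjective.

Let $\Lambda\subset J_1\times J_2\times J_3$ consist of the triples whose sum, together with $\sum_{i>3g}N_ix_i$, is the given class. It projects isomorphically onto the product of any two factors. For two given blocks, consider the configurations in $\Gamma^{2g}$ in which two points coincide, or one point is among those already fixed. They form a closed set of dimension less than $2g$, whose image is a proper closed subset of the corresponding product. A general point of $\Lambda$ avoids the three subsets so obtained, and any lift of it to $\Gamma^{3g}$ has the required property.
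\end{proof}

\section{Twisting Persson's curve by a cubic equation}

Consider the symmetric quadratic form
\begin{align*}
Q(\varphi_1,\varphi_2,\varphi_3)&=(\varphi_1+\varphi_2+\varphi_3)^2-4(\varphi_1\varphi_2+\varphi_2\varphi_3+\varphi_3\varphi_1)\\
&=(\varphi_3-\varphi_1-\varphi_2)^2-4\varphi_1\varphi_2.
\end{align*}
Persson's curve $Q(x^m,y^m,z^m)=0$, denoted by $\mathcal D_{2m}$ in \cite{DP}, has $3m$ points of type $A_{m-1}$, spread evenly over the coordinate lines. We modify it as follows.

Fix integers $n\geq1$, $m\geq3$ and $M\geq m+4$, and put
$$\kappa=2M+m(M-1).$$
Take sections $p,q$ of $nH$, a section $s$ of $3nH$, and sections $W_j$ of $(M-m-2-j)nH$ for $j=0,1,2$. Define
$$P(T)=T(T-p)(T-q)-s,\qquad \Phi(T)=T^M(T-q)+sT^m(W_0+W_1T+W_2T^2).$$
Let $\lambda_1,\lambda_2,\lambda_3$ be the roots of $P$, let $\varphi_i=\Phi(\lambda_i)$, and set
\begin{equation}\label{f}
f=Q(\varphi_1,\varphi_2,\varphi_3).
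\end{equation}
By symmetry, $f$ is a weighted homogeneous polynomial in $p,q,s,W_0,W_1,W_2$. It is a section of $2(M+1)nH$.

We assume that the curve $B:s=0$ is smooth, and that $p$ and $q$ have no common zero on it. In particular, none of $p$, $q$, $p-q$ vanishes identically on $B$. Along $B$ the roots of $P$ are $0,p,q$, and hence
\begin{equation}\label{onB}
f|_B=p^{2M}(p-q)^2.
\end{equation}
So the curve $C:f=0$ meets $B$ in two kinds of points, which we examine in turn. In local computations we trivialize $H$, and $\mathfrak m$ is the maximal ideal of the analytic local ring.

\begin{lemma}\label{smooth}
The curve $C$ is smooth at every point $x\in B$ with $p(x)=q(x)$.
\end{lemma}

\begin{proof}
Here $q(x)\neq0$. The root $\lambda_1$ which vanishes at $x$ is therefore holomorphic, and equals $s$ times a unit. Thus $\varphi_1\in(s^2)$, and
$$f\equiv(\varphi_2-\varphi_3)^2=u^2(\lambda_2-\lambda_3)^2\pmod{s^2},\qquad u=\frac{\Phi(\lambda_2)-\Phi(\lambda_3)}{\lambda_2-\lambda_3}.$$
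The function $u$ is a symmetric polynomial in $\lambda_2,\lambda_3$, so it is holomorphic, and $u(x)=q(x)^M\neq0$. Finally,
$$(\lambda_2-\lambda_3)^2=(p-q)^2+2(p+q)\lambda_1-3\lambda_1^2$$
has nonzero differential at $x$.
\end{proof}

\begin{lemma}\label{local}
Let $x\in B$ be a point where $p|_B$ vanishes to order $I\geq1$. Assume that $W_1(x)=W_2(x)=0$, and that $W_0|_B$ vanishes at $x$ to order $\rho$, with $1\leq\rho<(M-1)I$. Then $(C,x)$ has type $A_{h-1}$, where $h=\kappa I+\rho$.
\end{lemma}

\begin{proof}
Since $q(x)\neq0$, the root $\lambda_3$ with $\lambda_3(x)=q(x)$ is holomorphic, and so is every symmetric polynomial in $\lambda_1,\lambda_2$. We have
\begin{equation}\label{roots}
\lambda_3-q=\frac{s}{\lambda_3(\lambda_3-p)},\qquad\lambda_1\lambda_2=\frac s{\lambda_3},\qquad\lambda_1+\lambda_2\equiv p\pmod s.
\end{equation}
All the $W_j$ vanish at $x$, so $\varphi_3$ is $s$ times a unit. Moreover, $\lambda_1^j+\lambda_2^j\equiv p^j$ modulo $s\mathfrak m$ for $j\geq3$, and hence $\varphi_1+\varphi_2\equiv p^M(p-q)$ modulo $s\mathfrak m$. Therefore
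$$f=G^2-4F,\qquad F=\varphi_1\varphi_2,\qquad G=\varphi_3-\varphi_1-\varphi_2=us-p^M(p-q),$$
where $u$ is a unit.

Choose local coordinates $(t,s)$ at $x$. Then $(t,G)$ are also local coordinates, and the curve $G=0$ is a graph $s=s(t)$ with $\ord s(t)=MI$. In the rest of the proof, $\ord$ means the order in $t$ along this graph. A function of order less than $MI$ on $B$ has the same order on the graph. Thus $\ord p=I$ and $\ord W_0=\rho$. By \eqref{roots}, and since $M>2$, we can number the first two roots on the graph so that
$$\ord\lambda_1=(M-1)I,\qquad\ord\lambda_2=I.$$
In $\varphi_2=\Phi(\lambda_2)$, the first summand has order $MI$ and the second has larger order. In $\varphi_1=\Phi(\lambda_1)$, the first summand has order $M(M-1)I$. Since $\rho<\ord\lambda_1$, the second summand has order exactly
$$MI+m(M-1)I+\rho<(m+3)(M-1)I<M(M-1)I.$$
It follows that $\ord F=2MI+m(M-1)I+\rho=h$.

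It remains to control $F$ off the graph. As $s\equiv T(T-p)(T-q)$ modulo $P$, the polynomial $\Phi$ is divisible by $T^{m+1}$ modulo $P$. Hence $F$ is divisible by $(\lambda_1\lambda_2)^{m+1}$, that is, by $s^{m+1}$. Write
$$F=F_0(t)+GF_1(t)+G^2F_2(t,G).$$
Then $\ord F_0=h$ and $F_2(x)=0$. Since $\partial F/\partial G$ is divisible by $s^m$, we have $\ord F_1\geq mMI$. On the other hand, $h<(m+3)MI\leq2mMI$. Give $G$ the weight $1/2$ and $t$ the weight $1/h$. Then $f$ is the sum of $G^2$, a nonzero multiple of $t^h$, and terms of weighted degree greater than $1$.
\end{proof}

We now choose the sections. The next result realizes a list of large $A_k$ singularities, together with any simple singularities of small total Milnor number.

\begin{proposition}\label{construct}
Let $a,l\geq1$, $n=al$, $m\geq3$ and $M\geq m+4$ be integers, and let $\nu\geq\max(1,3g_a)$. Let $\cS'$ be a possibly empty list of simple types with total Milnor number $\mu'$. Assume that positive integers $N_i,\rho_i$, for $1\leq i\leq\nu$, satisfy
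\begin{gather}
\sum_iN_i=3ea^2l,\qquad\rho_i<(M-1)lN_i,\label{cond1}\\
\sum_i(\rho_i+1)+12\mu'\leq(M-m-15)n^2.\label{cond2}
\end{gather}
Put $h_i=\kappa lN_i+\rho_i$. Then $|2(M+1)nH|$ contains a reduced irreducible curve whose singularities are exactly $A_{h_1-1},\dots,A_{h_\nu-1}$ and the members of $\cS'$. Its singular points lie on the union of a smooth curve in $|3nH|$ and a smooth curve in $|nH|$.
\end{proposition}

\begin{proof}
\emph{The sections $p,q,s$.} Let $\Gamma:v=0$ be a smooth curve in $|aH|$, and put $p=v^l$. The divisor $3nH$ has degree $3ea^2l$ on $\Gamma$. By Lemma \ref{abel} and \eqref{H}, some section $s_0$ of $3nH$ on $X$ cuts out on $\Gamma$ a divisor $\sum N_ix_i$ with distinct points $x_i$. Put $s=s_0+vs'$, with $s'$ general. The curve $B:s=0$ is smooth away from the $x_i$ by Bertini's theorem. It is smooth at $x_i$ because $ds=ds_0+s'dv$ there. The divisor of $p|_B$ is $\sum lN_ix_i$. Let $q$ be any section of $nH$ which vanishes at no $x_i$.

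The discriminant of $P$ restricts to $p^2q^2(p-q)^2$ on $B$, so it is not identically zero. The closed set where $P$ has a triple root is disjoint from the ample curve $B$, so it is finite.

\smallskip
\emph{The conditions on $W_0,W_1,W_2$.} Let $\Gamma'\in|nH|$ be a general smooth curve. For the members of $\cS'$, choose distinct points $y\in\Gamma'\setminus B$ at which $P$ has three distinct roots. Let $g_y$ and $Z_y$ be given by Lemma \ref{jet}. Near $y$ the roots are holomorphic, distinct and nonzero. By the Vandermonde determinant, we can give $\varphi_1,\varphi_2,\varphi_3$ arbitrary values by a choice of germs $W_0,W_1,W_2$. The values
$$(\varphi_1,\varphi_2,\varphi_3)=(1,\,-g_y/4,\,1-g_y/4)$$
give $f=g_y$. We require the global sections $W_j$ to agree with these germs on $Z_y$. Then $f$ agrees with $g_y$ on $Z_y$.

On the subscheme $(\rho_i+1)x_i$ of $B$, we require that $W_1=W_2=0$ and that $W_0$ is the $\rho_i$-th power of a local parameter.

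The union $Z$ of all these subschemes lies in $B+4\Gamma'$. By \eqref{cond2},
$$7n+4+(\deg Z)/n\leq(M-m-4)n.$$
So Lemma \ref{interp} applies to each $W_j$. The sections satisfying our requirements form a nonempty affine space $W_j^0+V_j$, where $V_j$ has no base point on $X\setminus Z$ and separates its points.

For any such choice, $C$ has the required singularities at the points $y$, and by Lemma \ref{local} also at the points $x_i$. By \eqref{onB} and Lemma \ref{smooth}, it does not contain $B$ and is smooth at its other points on $B$. It remains to show that $C\cap U$ is smooth and irreducible for a general choice, where $U=X\setminus(B\cup Z)$.

\smallskip
\emph{The general member.} Let $\mathbb V\to U$ be the total space of the rank three bundle in which $(W_0,W_1,W_2)$ takes its values, with tautological sections $w_0,w_1,w_2$. Replacing $W_j$ by $w_j$ in \eqref{f} defines a hypersurface $\Sigma_0\subset\mathbb V$.

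Over a point $x\in U$ we have $s(x)\neq0$, so $T$ is invertible in the algebra $\CC[T]/(P_x)$. Hence $(w_0,w_1,w_2)\mapsto\Phi\bmod P_x$ is an affine isomorphism from the fibre $\mathbb V_x$ onto this algebra. It turns $f$ into a quadratic form. The rank of this form is the number of distinct roots of $P_x$, because $Q$ is nondegenerate and
$$Q(\varphi_1,\varphi_1,\varphi_3)=\varphi_3(\varphi_3-4\varphi_1),\qquad Q(\varphi_1,\varphi_1,\varphi_1)=-3\varphi_1^2.$$
So all fibres of $\Sigma_0\to U$ have dimension $2$, and the general one is an irreducible quadric cone. Every component of $\Sigma_0$ has dimension $4$ and thus dominates $U$. It follows that $\Sigma_0$ is irreducible.

A singular point of $\Sigma_0$ is singular on its fibre. The singular locus of the fibre is a point in rank $3$, a line in rank $2$, and a plane in rank $1$. The last two cases occur over sets of dimension at most $1$ and $0$, respectively. Hence $\dim\Sing\Sigma_0\leq2$.

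For $j=0,1,2$, put $\Sigma_{j+1}=\Sigma_j\cap\{w_j=W_j\}$. The divisor $w_j=W_j$ is a general member of the linear system spanned by $w_j-W_j^0$ and $V_j$. This system has no base point, and it separates points with different $(x,w_j)$. Suppose that $\Sigma_j$ is irreducible of dimension $4-j$. A point of $\Sigma_j$ is determined by $(x,w_j,\dots,w_2)$. The morphism defined by the system therefore has fibres of dimension at most $2-j$ on $\Sigma_j$, and its image has dimension at least $2$. By Bertini's theorems \cite[Th\'eor\`eme 6.3]{Jouanolou}, the scheme $\Sigma_{j+1}$ is irreducible of dimension $3-j$, and the dimension of the singular locus drops by at least one. Thus $\Sigma_3\cong C\cap U$ is smooth and irreducible.
\end{proof}

\section{Curves with a given collection of singularities}

We now fit the parameters of Proposition \ref{construct} to an arbitrary collection. Jacobi inversion on a curve in $|aH|$ needs about $a^2$ points, while a larger $a$ allows smaller singularities to be placed on that curve. The choice of $a$ below balances these two requirements. In this section, the constants implied by $O(\cdot)$ depend only on the polarized surface.

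\begin{proposition}\label{core}
Assume that the members of type $D$ in $\cS$ have total Milnor number at most $R^2$. Then there is a reduced irreducible curve $C\in|dH|$, with
$$d\leq\sqrt{4\mu/(3e)}+O(R),$$
whose singularities are the members of $\cS$ and at most $3g_1$ further points of type $A$. Its singular points lie on at most two smooth curves, each in a system $|bH|$ with $b=O(R)$ and $R=O(b)$.
\end{proposition}

\begin{proof}
Put $m=\lceil(\mu/r)^{1/8}\rceil$. Then
\begin{equation}\label{sizes}
R/2\leq\sqrt\mu/m\leq R,\qquad m^3\sqrt r\leq8R.
\end{equation}

\emph{Step 1: the case of bounded $m$.} Put $b=\lceil\sqrt\mu\rceil$, and apply Lemma \ref{jet} at $r$ points of a smooth curve in $|bH|$. By Lemma \ref{interp} and Bertini's theorems, a general section of $(16b+4)H$ with the prescribed restrictions defines an irreducible curve whose singularities are exactly the members of $\cS$. As $R\leq b=O(mR)$, this proves the proposition when $m$ is bounded. From now on we assume that $m$ exceeds a suitably large constant depending only on $(X,H)$.

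\smallskip
\emph{Step 2: large and small singularities.} Put $\theta=96em^3R$. By \eqref{sizes}, we have $\theta\sqrt r=O(R^2)$. Adjoin $3g_1$ members of type $A_{\lceil\theta\rceil}$ to $\cS$, keeping the notation $\mu,r,R$ for the original collection. Let $\mu_1\geq\mu_2\geq\cdots$ be the Milnor numbers of the members of type $A$ in the enlarged collection. Set
$$\nu_1=\max(1,3g_1),\qquad\nu_b=6eb^2\quad(b\geq2).$$
This sequence is increasing, and $\nu_b\geq\max(b^2,3g_b)$.

Call $b\geq1$ \emph{admissible} if at least $\nu_b$ of the $\mu_i$ satisfy $\mu_i\geq\theta/b$. Let $a$ be the largest admissible integer, and let $\nu$ be the number of indices with $\mu_i\geq\theta/a$. If no integer is admissible, put $\nu=0$; in that case $g_1=0$ and $\nu_1=1$. The members with indices $1,\dots,\nu$ are called large. All the other members, including those of types $D$ and $E$, form the list $\cS'$.

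Let $i>\nu$, and let $b$ be the largest integer with $\nu_b\leq i$. Then $\mu_i<\theta/b$. Indeed, otherwise $b$ would be admissible, so that $b\leq a$ and $\mu_i\geq\theta/a$. As $i<\nu_{b+1}\leq24eb^2$, we get $\mu_i<5\theta\sqrt{e/i}$. The sum of these numbers is $O(\theta\sqrt r)$. The members of types $D$ and $E$ contribute at most $R^2+8r$. Therefore
\begin{equation}\label{small}
\mu'=O(R^2),\qquad\mu^*:=\mu_1+\dots+\mu_\nu=\mu+O(R^2).
\end{equation}
Since $R^2\leq4\mu/m^2$ and $m$ is large, we have $\mu/2\leq\mu^*\leq2\mu$. In particular $\nu>0$, so $a$ exists. As $a$ is admissible and $a+1$ is not,
\begin{equation}\label{nu}
\max(a^2,3g_a)\leq\nu<24ea^2,\qquad a=O(\sqrt r)=O(R/m^3).
\end{equation}

\emph{Step 3: the contact orders.} Let $M$ be any integer with $m+4\leq M\leq2m$. The estimates in this step are uniform in $M$. We have
$$m^2\leq\kappa\leq4m^2,\qquad\kappa\leq(m+3)(M-1).$$
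Define the integer $l\geq0$ by
\begin{equation}\label{l}
\kappa l(3ea^2l+\nu)\leq\mu^*<\kappa(l+1)\bigl(3ea^2(l+1)+\nu\bigr),
\end{equation}
and put $n=al$. By \eqref{nu}, the right-hand side is at most $108em^2a^2(l+1)^2$. With \eqref{sizes}, this gives $a(l+1)\geq R/(30\sqrt e)$. Since $a=O(R/m^3)$ and $m$ is large, we have $l\geq1$. Using also the left-hand inequality in \eqref{l}, we obtain
\begin{equation}\label{n}
\frac R{60\sqrt e}\leq n\leq\frac1m\sqrt{\frac{\mu^*}{3e}}\leq R.
\end{equation}
Again by \eqref{l} and \eqref{nu},
$$0\leq\sum_{i=1}^\nu\Bigl\lfloor\frac{\mu_i}{\kappa l}\Bigr\rfloor-3ea^2l\leq9ea^2+2\nu\leq11e\nu.$$
Lowering each summand by at most $11e$, we find integers $N_i$ such that
$$\sum_{i=1}^\nu N_i=3ea^2l,\qquad\frac{\mu_i}{\kappa l}-12e<N_i\leq\frac{\mu_i}{\kappa l}.$$
Put $\rho_i=\mu_i+1-\kappa lN_i$, so that $1\leq\rho_i\leq12e\kappa l$. For a large singularity we have $\mu_i/(\kappa l)\geq\theta/(\kappa n)\geq24em$. Hence $N_i>12e(2m-1)\geq12e(m+3)$, and
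$$\rho_i\leq12e(m+3)(M-1)l<(M-1)lN_i.$$
This proves \eqref{cond1}. Moreover, by \eqref{nu} and \eqref{n},
$$\sum_{i=1}^\nu(\rho_i+1)=O(m^2la^2)=O(m^2an)=O(R^2).$$
Together with \eqref{small} and \eqref{n}, this gives
$$\sum_{i=1}^\nu(\rho_i+1)+12\mu'\leq\beta n^2,$$
where the positive integer $\beta$ depends only on $(X,H)$.

\smallskip
\emph{Step 4: conclusion.} Take $M=m+15+\beta$, which is at most $2m$ because $m$ is large. Then \eqref{cond2} holds. Proposition \ref{construct} gives an irreducible curve whose singularities are exactly those of the enlarged collection, since $h_i=\mu_i+1$. It lies in $|dH|$, where, by \eqref{n} and \eqref{small},
$$d=2(M+1)n=2mn+O(R)\leq\sqrt{4\mu/(3e)}+O(R).$$
The last assertion follows from Proposition \ref{construct} and \eqref{n}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{surf}]
In the plane, let $H=L$ be a line, so that $e=1$ and $g_1=0$. Then Theorem \ref{main} b) is contained in Proposition \ref{core}. On a general surface, let $H$ be a fixed very ample multiple of $L$ satisfying \eqref{H}.

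Let $\cS$ be arbitrary, and replace each member $D_k$ by $A_{k-3}$. This increases neither $\mu$ nor $R$. Let $C_1$ be the curve given by Proposition \ref{core} for the new collection, and mark the points which correspond to the replaced members. Let $Z$ be the union of the first infinitesimal neighbourhoods in $X$ of all singular points of $C_1$. It has degree $O(r)=O(R^2)$, and it lies in twice the sum of the smooth curves of Proposition \ref{core}. So Lemma \ref{interp} applies to $Z$ with some $t=O(R)$.

By this lemma and Bertini's theorem, there is a smooth curve $C_2\in|tH|$ with the following properties. It passes through each marked point in a direction outside the tangent cone of $C_1$, it avoids the other singular points of $C_1$, and it is transversal to $C_1$ elsewhere. On $C_1\cup C_2$, each marked point $A_{k-3}$ becomes a point $D_k$, see \cite[Proposition 5.7]{DP}, and the other new singularities are nodes. This curve lies in $|d_1L|$ with
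$$d_1\leq\sqrt{4\mu/(3L^2)}+O(R).$$
If the constant $c$ is large enough, then $(d-d_1)L$ is very ample for every $d$ in the stated range. Adding a general member of $|(d-d_1)L|$ creates only nodes, and this completes the proof.
\end{proof}

\section{Examples and consequences}

\begin{example}
In the plane, take $a=1$, $l=n$, $M=m+21$ and $\rho_i=1$ in Proposition \ref{construct}, with $\cS'$ empty. Then $\kappa=m^2+22m+42$. For every $m\geq3$ and every partition $3n=N_1+\dots+N_\nu$, we get an irreducible curve $C$ of degree $d=2(m+22)n$ whose singularities are exactly
$$A_{\kappa nN_1},\ \dots,\ A_{\kappa nN_\nu}.$$
Here $\tau(C)=\frac34d^2-33nd+126n^2$. For fixed $n$ and growing $m$, the curve misses the value of a maximizing curve by $O(d)$. The expected dimension $d(d+3)/2-\tau(C)$ of its equisingular family is about $-d^2/4$.
\end{example}

Theorem \ref{main} gives the following sufficient condition, in which the constant $\frac34$ is optimal by Proposition \ref{upper}.

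\begin{corollary}\label{eps}
For every $\varepsilon>0$ there is $\delta>0$ with the following property. Any collection with $r\leq\delta d^2$ and $\mu\leq(\frac34-\varepsilon)d^2$ occurs on a reduced plane curve of degree $d$ whose other singular points are nodes.
\end{corollary}

\begin{proof}
We have $\sqrt{4\mu/3}\leq(1-\frac23\varepsilon)d$ and $R\leq\delta^{1/8}d$. So Theorem \ref{main} a) applies with $\delta=(2\varepsilon/(3c))^8$.
\end{proof}

The next consequence concerns the extremal problem of \cite[Section 4]{DP}, with the number of points fixed and their type varying. The case $t=1$ is the problem of \cite{GZN,Orevkov}.

\begin{corollary}
Fix $t\geq1$, and let $k_t(d)$ be the largest $k$ such that some simply singular plane curve of degree $d$ has $t$ points of type $A_k$. Then
$$k_t(d)=\frac{3d^2}{4t}+O(d^{7/4}).$$
The same holds for $D_k$ in place of $A_k$.
\end{corollary}

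\begin{proof}
Here $\mu=tk\leq\frac34d^2$ by Proposition \ref{upper}. In this range $R=O(d^{3/4})$, so the lower bound follows from Theorem \ref{main} a).
\end{proof}

For the double planes which motivated Persson, we find that any collection of large rational double points can account for almost all of $H^{1,1}$.

\begin{corollary}
For every collection $\cS$ there is a double plane whose singularities are rational double points of the types listed in $\cS$, and possibly further nodes, and whose minimal resolution $Y$ has Picard number $\rho(Y)$ satisfying
$$\mu<\rho(Y)\leq h^{1,1}(Y)\leq\bigl(1+O((r/\mu)^{1/8})\bigr)\mu.$$
\end{corollary}

\begin{proof}
Take the least even degree $d$ allowed by Theorem \ref{main} a). The exceptional curves and the pull-back of a line give $\rho(Y)>\mu$. Moreover, $h^{1,1}(Y)=\frac34d(d-2)+2\leq\mu+O(R\sqrt\mu)$.
\end{proof}

\begin{remark}
In Corollary \ref{eps}, the number $\delta$ must tend to zero with $\varepsilon$. This follows from the two results which link maximizing curves to free curves in \cite{DP}. Fix $k$, and let $C:f=0$ be a curve of large degree $d$ with only nodes and $A_k$ points. By \cite[Theorem 2.1]{DS}, the least degree of a nonzero derivation killing $f$ satisfies
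$$\mdr(f)\geq\Bigl(\frac12+\frac1{k+1}\Bigr)d-2.$$
When $j=\mdr(f)\geq d/2$, the bound of du Plessis and Wall \cite{dPW} reads
$$\tau(C)\leq(d-1)(d-j-1)+j^2-\binom{2j-d+2}2=\frac34d^2-\Bigl(j-\frac d2\Bigr)^2+O(d).$$
Hence $\tau(C)\leq\bigl(\frac34-(k+1)^{-2}\bigr)d^2+O(d)$. But a collection of $A_k$ points with $\mu\leq\frac34d^2$ has fewer than $d^2/k$ members. So $\varepsilon<(k+1)^{-2}$ forces $\delta<1/k$.
\end{remark}

Our method uses further nodes to reach every degree and to produce large $D_k$ points, and we have no reason to think that its error term is the best possible.

\begin{question}
Can the curve in Theorem \ref{main} a) always be chosen irreducible and without further nodes? Can the term $cR$ be replaced by $c\sqrt r$?
\end{question}

\end{document}
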